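\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MI}{\mathsf I}
\newcommand{\Ent}{\mathsf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\conv}{\operatorname{conv}}
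\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\textbf{Injective-norm chaining minoration\\for Gaussian chaos of every order}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite set $T$ of tensors of order $d$ satisfies
\[
 \gamma_{2,2}(T,\norm{\cdot}_{\mathrm{inj}})
 \le C_d\,\E\max_{A\in T}A(g_1,\ldots,g_d),
\]
where the $g_j$ are independent standard Gaussian vectors. This gives
Sudakov minoration in the injective norm for chaos of every order. For
matrices it strengthens the recent operator-norm minoration of Bednorz,
Martynek and Meller from a single scale to a square sum over all scales.
The square is optimal; in particular, the same inequality for $\gamma_2$
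is false. The proof bounds from below a width that is superadditive along
martingales. A Gibbs coupling reduces the entropy of norming vectors, and
these vectors are then disclosed at a random resolution, at a bounded
information cost per round.
\end{abstract}

\section{Results, notation, and the plan of the proof}
\label{sec:results}

Fix $d\ge2$. We identify a real tensor
$A\in\R^{n_1}\otimes\cdots\otimes\R^{n_d}$ with the multilinear form
$A(x)=A(x_1,\ldots,x_d)$ on $\HH=\R^{n_1}\oplus\cdots\oplus\R^{n_d}$.
Let $\BB$ be the product of the $d$ Euclidean unit balls and let
$g=(g_1,\ldots,g_d)$ be a standard Gaussian vector in $\HH$. For a finite
nonempty set $T$ of tensors, put
\[
 \norm A=\max_{x\in\BB}A(x),\qquad S(T)=\E\max_{A\in T}A(g).
\]
Thus $\norm\cdot$ is the injective norm, which for matrices is the operator
norm. Distances between tensors refer to this norm. We use $|\cdot|$ for
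the Euclidean norm and $\norm\cdot_{\HS}$ for the Hilbert--Schmidt norm.
The constants $c,C>0$ depend only on $d$ and may vary between occurrences.

An increasing sequence $(\cA_n)_{n\ge0}$ of partitions of $T$ is admissible
if $\cA_0=\{T\}$ and $\#\cA_n\le2^{2^n}$. With $\cA_n(A)$ the cell
containing $A$, Talagrand's functionals \cite{TalagrandBook} are
\[
 \gamma_{2,\beta}(T)=\inf_{(\cA_n)}\max_{A\in T}
 \Big(\sum_{n\ge0}\big(2^{n/2}\diam\cA_n(A)\big)^\beta\Big)^{1/\beta}.
\]
The usual functional $\gamma_2$ is $\gamma_{2,1}$.

\begin{theorem}\label{thm:main}
For every $d\ge2$ and every finite nonempty set $T$ of tensors of order $d$,
\begin{equation}\label{eq:main}
 \gamma_{2,2}(T)\le C\,S(T).
\end{equation}
In particular, the covering numbers in the injective norm satisfy
\begin{equation}\label{eq:sudakov}
 \varepsilon\sqrt{\log N(T,\varepsilon)}\le C\,S(T)\qquad(\varepsilon>0).
\end{equation}
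\end{theorem}

\begin{proposition}\label{prop:sharp}
For every $d\ge2$ and all large $n$ there is a finite set $T_n$ of tensors
of order $d$ such that, for $1\le\beta\le2$,
\[
 S(T_n)\le C\sqrt{n\log n},\quad
 \gamma_{2,\beta}(T_n)\ge c\sqrt n\,(\log n)^{1/\beta},\quad
 \sup_{\varepsilon>0}\varepsilon\sqrt{\log N(T_n,\varepsilon)}\le C\sqrt n .
\]
\end{proposition}

Hence $\gamma_{2,2}$ cannot be replaced by $\gamma_{2,\beta}$ for any
$\beta<2$. Also, \eqref{eq:main} gives the correct order of $S(T_n)$, while
\eqref{eq:sudakov} does not.

The case $d=2$ of \eqref{eq:sudakov} is the main theorem of Bednorz,
Martynek and Meller \cite{BMM}, which answered Research Problem 15.1.16 of
\cite{TalagrandBook}. It builds on the Hilbert--Schmidt minoration of
\cite{TalagrandChaos}. To our knowledge, \eqref{eq:sudakov} is new for
$d\ge3$ and \eqref{eq:main} is new for all $d\ge2$. Neither of the two
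earlier minorations is used below. We do take from \cite{BMM} the idea of an
adaptive experiment whose messages describe directions that norm the
posterior error. Our use of \eqref{eq:sign} is related to the averaging in
their Lemma 4.1. For linear processes, couplings and information were used
to prove chaining lower bounds in \cite{Liu,Zadik}.

Section~\ref{sec:width} introduces a width $V$ whose square is
superadditive. Section~\ref{sec:witness} replaces the vectors that norm a
random tensor by vectors from a short list.
Section~\ref{sec:multiscale} describes such vectors at all resolutions.
Section~\ref{sec:experiment} combines these steps into a minoration of $V$
at one scale, and Section~\ref{sec:partition} sums over the scales.

We write $\Ent$, $\MI$ and $\KL$ for entropy, mutual information and relative
entropy, with natural logarithms. A random vector $h$ is $s$-subgaussian if
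$\E e^{\ip vh}\le e^{s^2|v|^2/2}$ for all $v$. Two theorems of Talagrand are
needed.
\begin{itemize}
\item \emph{Subgaussian comparison} \cite{TalagrandBook,vanHandel}. If $h$ is
$1$-subgaussian and $Y$ is standard Gaussian in $\R^n$, then
$\E\max_{v\in E}\ip vh\le C\,\E\max_{v\in E}\ip vY$ for all finite
$E\subset\R^n$.
\item \emph{Transportation inequality} \cite{TalagrandTransport}. Let $\gamma$
be the standard Gaussian measure and let $Y$ have law $\pi$ with
$\KL(\pi\Vert\gamma)<\infty$. The increasing triangular rearrangement maps
$Y$ to a standard Gaussian $Y'$ with $\E|Y-Y'|^2\le2\KL(\pi\Vert\gamma)$.
\end{itemize}

We end this section with some elementary estimates. For a tuple
$u=(x_j)_{j\in J}$ with $|x_j|\le2$, put
$\sigma_u(g)=\prod_{j\in J}\sqrt{\pi/2}\,|x_j|\sgn\ip{x_j}{g_j}$. Then
\begin{equation}\label{eq:sign}
 |\sigma_u|\le C,\qquad
 \E\Big[\sigma_u(g)\bigotimes_{j\in J}g_j\Big]=\bigotimes_{j\in J}x_j .
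\end{equation}
Let $\widetilde T=\conv T-\conv T$. By symmetry,
$\E\max_{B\in\widetilde T}|B(g)|=2S(T)$. Write $B(g_I,\cdot)$ for the tensor
obtained by inserting $g_i$ in the slots $i\in I$. Applying \eqref{eq:sign}
in the other slots gives
\begin{equation}\label{eq:partial}
 \E\max_{B\in\widetilde T}\norm{B(g_I,\cdot)}\le CS(T).
\end{equation}
The $j$th block of the gradient $\nabla B(g)\in\HH$ is the vector obtained
by inserting $g_i$ in all slots $i\ne j$. Therefore
\begin{equation}\label{eq:gradient}
 \diam T\le CS(T),\qquad
 \E\max_{B\in\widetilde T}|\nabla B(g)|\le CS(T),\qquad
 \norm B_{\HS}\le C\,\E|\nabla B(g)|.
\end{equation}
The first two bounds are cases of \eqref{eq:partial}. The third is the
Khintchine inequality in Hilbert space, applied $d-1$ times.

\section{A superadditive gradient width}
\label{sec:width}

For a random tensor $A$ with finitely supported law $\nu$, define
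\[
 V(A)=V(\nu)=\sup\E\ip{\nabla A(g)}h .
\]
The supremum runs over all joint laws of $(A,g,h)$ in which $g$ is standard
Gaussian and \emph{independent of $A$}, and $h\in\HH$ is $1$-subgaussian
conditionally on $g$. The width $V$ is nonnegative, positively homogeneous,
and invariant under translation of $A$.

\begin{lemma}\label{lem:width}
If $A$ takes values in $T$, then $V(A)\le CS(T)$. If $Z$ takes finitely many
values and $\nu_Z$ is the conditional law of $A$ given $Z$, then
\begin{equation}\label{eq:superadditive}
 V(A)^2\ge V\big(\E[A\mid Z]\big)^2+\big(\E V(\nu_Z)\big)^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $g'$ be an independent copy of $g$. Subgaussian comparison, applied for
fixed $g$, gives
$V(A)\le C\,\E\max_{B\in T}\ip{\nabla B(g)}{g'}\le CdS(T)$.

For \eqref{eq:superadditive}, take a nearly optimal coupling $(M,g,h_0)$ for
$M=\E[A\mid Z]$, and draw $Z$ from its conditional law given $M$. Given
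$(Z,g,h_0)$, draw $(A,h_1)$ from a nearly optimal coupling for $\nu_Z$,
conditioned on the value of $g$. Then $A$ is independent of $g$ and
$\E[A\mid Z,g,h_0]=M$. Conditionally on $g$, the vector
$h_0\cos\theta+h_1\sin\theta$ is $1$-subgaussian for $0\le\theta\le\pi/2$.
Thus $V(A)\ge V(M)\cos\theta+\E V(\nu_Z)\sin\theta$, and we optimize in
$\theta$.
\end{proof}

Vectors $h$ will usually be built as martingale sums. Let $(\cF_t)$ be a
filtration, let $g$ be independent of $A$ and of the filtration, and put
$D_t=A-\E[A\mid\cF_{t-1}]$. If $\zeta_t\in\HH$ is bounded and measurable with
respect to $\cF_t$ and $g$, then
\begin{equation}\label{eq:centering}
 \E\ip{\nabla D_t(g)}{\zeta_t}=\E\ip{\nabla A(g)}{\zeta_t^\circ},
 \qquad\text{where }\ \zeta_t^\circ=\zeta_t-\E[\zeta_t\mid\cF_{t-1},g].
\end{equation}

\section{Norming vectors of small entropy}
\label{sec:witness}

In Sections~\ref{sec:witness}--\ref{sec:experiment} we assume $\diam T\le1$
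and write $S=S(T)$. We fix $0<\delta<1/2$ and an integer $L$, and set
\begin{equation}\label{eq:parameters}
 Q=2^L,\qquad q=\delta^3Q,\qquad \lambda=\delta\sqrt q,\qquad r=\delta^4q .
\end{equation}
The number $Q$ is assumed large in terms of $d$ and $\delta$. Constants
denoted by $K$ may depend on $d$ and $\delta$. Those denoted by $c,C$ do not
depend on $\delta$.

Let $A$ have law $\nu$ on $T$ and put $D=A-\E A$, so that $\norm D\le1$. A
random element $Z$, defined jointly with $A$, is called \emph{cheap} if
$\MI(A;Z)\le4dq$. Given distinct slots $i,j$, a \emph{frame} is a finitely
valued random tuple $u=(x_k)_{k\ne i,j}$ with $|x_k|\le1$. It is empty if
$d=2$. Inserting $u$ in $D$ gives an $n_i\times n_j$ matrix $D_u$. Define
\begin{align*}
 F(\nu)&=\sup\big\{\E\max_{x\in\cX}D(x):\
      \cX\subset\BB,\ \log\#\cX\le\delta^2Q\big\},\\
 G_{ij}(\nu)&=\sup\big\{\E|D_u^TY|\one_{\{\norm{D_u}_{\HS}\le\lambda\}}:\
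      (u,Y)\text{ cheap}\big\},\\
 U(\nu)&=\sup\big\{\E\norm{\E[D\mid Z]}_{\HS}:\
      Z\text{ cheap and finitely valued}\big\}.
\end{align*}
In $F$ the set $\cX$ is deterministic. In $G_{ij}$, $u$ is a frame and
$Y\in\R^{n_i}$ is standard Gaussian and independent of $u$.

\begin{proposition}\label{prop:reduction}
For every law $\nu$ on $T$,
\begin{equation}\label{eq:reduction}
 \E\norm D\le C\Big(\delta+F(\nu)+\frac1{\sqrt q}\sum_{i\ne j}G_{ij}(\nu)\Big)
 +K\Big(\frac{U(\nu)}{Q^{1/2}}+\frac{V(\nu)}Q+\frac S{Q^{3/2}}\Big).
\end{equation}
\end{proposition}

\subsection{A Gibbs coupling}

The following coupling is the optimizer in entropic optimal transport to a
Gaussian measure; compare \cite{Liu}.

\begin{lemma}\label{lem:gibbs}
Let $\omega$ take finitely many values, let $x=x(\omega)\in\R^n$, and let
$s>0$. One can couple $\omega$ with a standard Gaussian $Y\in\R^n$ so that
$\MI(\omega;Y)\le s^2\E|x|^2$ and, for every real $f=f(\omega)$ and distinct
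coordinates $a_1,\ldots,a_k$,
\begin{equation}\label{eq:cumulant}
 \E[fY_{a_1}\cdots Y_{a_k}]=s^k\,\E\,\kappa_Y(f,x_{a_1},\ldots,x_{a_k}).
\end{equation}
Here $\kappa_Y$ is the joint cumulant conditionally on $Y$.
\end{lemma}
\begin{proof}
Let $\pi$ be the law of $\omega$, restricted to its support. On the
hyperplane $\sum_w\pi_w\psi_w=0$ consider
\[
 \Psi(\psi)=\E\log\sum_w\pi_we^{\psi_w+s\ip{x(w)}Y}.
\]
This function is strictly convex, and nonnegative by Jensen's inequality. It
is coercive because $\Psi(\psi)\ge\max_w\psi_w+\min_w\log\pi_w$. Let $\psi$
be its minimizer. Given $Y$, draw $\omega$ with probabilities proportional
to $\pi_we^{\psi_w+s\ip{x(w)}Y}$. The first-order condition says that
$\omega$ has law $\pi$. The derivatives of $\E[f\mid Y]$ in $Y$ are
conditional cumulants multiplied by powers of $s$, so Gaussian integration by
parts gives \eqref{eq:cumulant}. Finally, by the case $k=1$,
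\[
 \MI(\omega;Y)=s\,\E\ip xY-\Psi(\psi)
 \le s^2\,\E\tr\operatorname{Cov}(x\mid Y)\le s^2\E|x|^2.\qedhere
\]
\end{proof}

A \emph{replica} $\omega^*$ is a conditionally independent copy of $\omega$
given $Y$. With $x^*=x(\omega^*)$ and $f=f(\omega)\in\R^n$, the case $k=1$
reads
\begin{equation}\label{eq:replica}
 \E\ip fx=\E\ip f{x^*}+s^{-1}\E\ip fY .
\end{equation}
We shall apply the lemma conditionally on other variables. The vector $Y$ is
then independent of those variables, and replicas are drawn given both them
and $Y$.

\subsection{Hilbert--Schmidt norms and short lists}

\begin{lemma}\label{lem:hs}
If $u$ is a frame with $\MI(A;u)\le3dq$, then
\[
 \E\norm{D_u}_{\HS}\le U(\nu)+CV(\nu)/\sqrt r+6\sqrt r .
\]
\end{lemma}
\begin{proof}
Let the free slots be $1$ and $2$. Put $B=D_u$ and
$X=B/\max(\norm B_{\HS},\sqrt r)$. Then
\[
 \norm X_{\HS}\le1,\qquad\norm X\le r^{-1/2},\qquad
 \ip BX\ge\norm B_{\HS}-\sqrt r .
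\]
Take $g$ independent of $(A,u)$. Conditionally on $(u,g_2)$, apply
Lemma~\ref{lem:gibbs} to $\omega=A$, $x=Xg_2$ and $s=\sqrt r$, without using
the other blocks of $g$. Let $X^*$ correspond to the replica $A^*$. By
\eqref{eq:replica},
\[
 \E\ip BX=\E\ip{Bg_2}{Xg_2}=\E\ip{Bg_2}{X^*g_2}+r^{-1/2}\E\ip{Bg_2}Y .
\]
The vector $h=(\sigma_u(g)Y,0,\ldots,0)$ is $C$-subgaussian given $g$. By
\eqref{eq:sign},
$\E\ip{Bg_2}Y=\E\ip{\nabla D(g)}h\le CV(\nu)$.

Both $(A,u)$ and $(A^*,u)$ are independent of $g_2$. Hence
\[
 \MI(A;A^*,g_2\mid u)=\MI(A;A^*\mid u,g_2)\le r\,\E|Xg_2|^2\le r .
\]
It follows that $(u,A^*)$ is cheap and that $\MI(A,A^*,u;g_2)\le r$. The
first fact gives $\E\ip B{X^*}\le U(\nu)$. To use the second, put $W=B^TX^*$,
so that $\norm W_{\HS}\le1$ and $\norm W\le r^{-1/2}$. For a fixed matrix
with these bounds and $\theta=\sqrt r/4$, diagonalization of its symmetric
part gives
\[
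 \log\E\exp\big(\theta(g_2^TWg_2-\tr W)\big)\le2\theta^2 .
\]
The variational formula for relative entropy now yields
$\E(g_2^TWg_2-\tr W)\le(r+2\theta^2)/\theta\le5\sqrt r$. Thus
$\E\ip{Bg_2}{X^*g_2}\le U(\nu)+5\sqrt r$.
\end{proof}

The next lemma is a random coding argument.

\begin{lemma}\label{lem:list}
If $x\in\BB$ is cheap and finitely valued, then $\E D(x)\le F(\nu)+C\delta$.
\end{lemma}
\begin{proof}
Let $\pi$ be the law of $x$ and put $b=\delta^2Q/2$. For each value of $A$,
let $\theta(A)\in[-1,1]$ be the largest number with
$\pi\{x':D(x')\ge\theta(A)\}\ge e^{-b}$. The event $\{D(x)>\theta(A)\}$ has
probability at most $e^{-b}$ under $\nu\otimes\pi$. By data processing, its
probability under the joint law is at most $(4dq+\log2)/b\le C\delta$. Hence
$\E D(x)\le\E\theta(A)+C\delta$.

Let $\cX$ consist of $\lfloor e^{2b}\rfloor$ independent samples from $\pi$,
independent of $A$. The probability that $\max_{\cX}D<\theta(A)$ is at most
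$\exp(-\lfloor e^{2b}\rfloor e^{-b})\le\delta$. Some realization of $\cX$
therefore has $\E\max_{\cX}D\ge\E\theta(A)-2\delta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}

We first show, for $0\le k\le d-2$, that there are a set $J$ of $k$ slots and
a finitely valued $x\in\BB$ such that
\begin{equation}\label{eq:induction}
 \MI(A;x_J)\le3kq,\qquad \E\norm D\le C\,\E D(x)+CSq^{-3/2}.
\end{equation}
For $k=0$ choose $x=x(A)$ with $D(x)=\norm D$. Suppose \eqref{eq:induction}
holds for some $k<d-2$, and number the slots so that $1,2,3\notin J$.
Conditionally on $x_J$, apply Lemma~\ref{lem:gibbs} to $\omega=(A,x)$, the
vector $(x_1,x_2,x_3)$, and $s=\sqrt q$. This gives a standard Gaussian
$Y=(Y_1,Y_2,Y_3)$ with $\MI(A;Y\mid x_J)\le3q$.

Let $B=D(\cdot,\cdot,\cdot,x_4,\ldots,x_d)$. By \eqref{eq:cumulant} and
\eqref{eq:partial},
\[
 \Big|\E\sum_{a,b,e}\kappa_Y(B_{abe},x_{1,a},x_{2,b},x_{3,e})\Big|
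 =q^{-3/2}|\E B(Y_1,Y_2,Y_3)|\le CSq^{-3/2}.
\]
Expand the cumulant as a sum over partitions of its four arguments. The
one-block partition contributes $\E D(x)$. For any other partition, evaluate
the block containing $B$ at $\omega$ and the remaining blocks at independent
replicas. Its contribution is then a numerical multiple of
$\E D(x_1',x_2',x_3',x_4,\ldots,x_d)$, where at least one $x_i'$ comes from a
replica. For this $i$,
\[
 \MI(A;x_J,x_i')\le\MI(A;x_J,Y)\le3(k+1)q .
\]
Choose the term of largest absolute value, change the sign of $x_i'$ if
necessary, and add $i$ to $J$. This proves \eqref{eq:induction} for $k+1$.

Now take $k=d-2$, say with $J=\{3,\ldots,d\}$. Put $u=x_J$ and
$B=D_u\one_{\{\norm{D_u}_{\HS}\le\lambda\}}$. With $\omega=(A,x)$ and
$s=\sqrt q$, apply Lemma~\ref{lem:gibbs} to $x_1$ conditionally on $u$,
obtaining $Y_1$ and a replica vector $x_1^*$. Then apply it to $x_2$
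conditionally on $(u,x_1^*)$, obtaining $Y_2$ and $x_2^*$. Each application
adds at most $q$ to the information about $A$. So $(u,Y_1)$, $(u,Y_2)$ and
$(x_1^*,x_2^*,u)$ are cheap. Two uses of \eqref{eq:replica} give
\[
 \E B(x_1,x_2)=\E B(x_1^*,x_2^*)
   +q^{-1/2}\big(\E B(Y_1,x_2)+\E B(x_1^*,Y_2)\big).
\]
Since $\norm{D_u}\le1$, we conclude that
\[
 \E D(x)\le\E D(x_1^*,x_2^*,u)+2\Prob(\norm{D_u}_{\HS}>\lambda)
   +q^{-1/2}\big(G_{12}(\nu)+G_{21}(\nu)\big).
\]
Bound the first term by Lemma~\ref{lem:list} and the second by Markov's
inequality and Lemma~\ref{lem:hs}. As $\sqrt r/\lambda=\delta$, this and
\eqref{eq:induction} prove \eqref{eq:reduction}.\qed

\begin{remark}
The induction uses three slots at a time because two would give an error of
order $S/Q$. Such errors could not be summed over the scales in
Section~\ref{sec:partition}.
\end{remark}

\section{A multiscale description of a random vector}
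\label{sec:multiscale}

Decompositions with little information and small conditional covariance were
found by Eldan \cite{Eldan}; see also \cite{EM}. We need a subgaussian
version, which expresses the optimality of a rate--distortion channel.

\begin{lemma}\label{lem:split}
Let $x$ be a finitely valued random vector and let $\tau>0$. There is a
finitely valued $Z$ such that, with $\bar x=\E[x\mid Z]$,
\[
 \MI(x;Z)\le\tau\,\E|\bar x-\E x|^2,\qquad \tau\,\E|x-\bar x|^2\le\Ent(x\mid Z),
\]
and $x-\bar x$ is $(2\tau)^{-1/2}$-subgaussian conditionally on $Z$.
\end{lemma}
\begin{proof}
For a law $\pi$ on the range of $x$, let $m(\pi)$ be its mean and put
$\phi(\pi)=\tau|m(\pi)|^2+\Ent(\pi)$. Among the finite mixtures
$\sum_zp_z\pi_z$ equal to the law of $x$, choose one that maximizes
$\sum_zp_z\phi(\pi_z)$. It exists because the graph of $\phi$ has a compact
convex hull. Let $Z$ be the mixing index. Comparison with the trivial
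mixture proves the first inequality.

Let $\pi$ be a component of positive weight and let $\pi'\ll\pi$. For small
$\theta>0$ write $\pi=\theta\pi'+(1-\theta)\pi_\theta$. By maximality,
$\theta\phi(\pi')+(1-\theta)\phi(\pi_\theta)\le\phi(\pi)$. Differentiating at
$\theta=0$ gives
\[
 \tau|m(\pi')-m(\pi)|^2\le\KL(\pi'\Vert\pi).
\]
Point masses $\pi'$ give the second inequality. Finally,
\[
 \log\E_\pi e^{\ip v{x-m(\pi)}}
 =\sup_{\pi'}\big\{\ip v{m(\pi')-m(\pi)}-\KL(\pi'\Vert\pi)\big\}
 \le\frac{|v|^2}{4\tau}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:multiscale}
Suppose that $|x|\le1$ and that $x$ takes at most $e^{\delta^2Q}$ values.
There are finitely valued $Z_0,\ldots,Z_L$ and vectors
$y_l=y_l(Z_0,\ldots,Z_l)$ with $|y_l|\le2$ such that
\begin{equation}\label{eq:approximation}
 \E|x-y_L|\le C\delta,\qquad
 \sum_{l=0}^L2^{-l}\,\MI(x;Z_l\mid Z_0,\ldots,Z_{l-1})\le1 .
\end{equation}
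Moreover, with $y_{-1}=0$, the increments $\xi_l=y_l-y_{l-1}$ satisfy, for all
$v$ and all $k\ge2$,
\begin{equation}\label{eq:increments}
 \big(\E|\ip v{\xi_l}|^k\big)^{1/k}\le C\sqrt k\,2^{-l/2}|v|,\qquad
 \sum_{l=0}^L2^l\,\E\ip v{\xi_l}^2\le\delta^{-2}|v|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Obtain $Z_l$ from Lemma~\ref{lem:split} with $\tau=2^l$, conditionally on
$Z_0,\ldots,Z_{l-1}$. Put $\bar x_l=\E[x\mid Z_0,\ldots,Z_l]$,
$\bar x_{-1}=0$ and $\Delta_l=\bar x_l-\bar x_{l-1}$. The information in $Z_l$
is at most $2^l\E|\Delta_l|^2$, and $\sum_l\E|\Delta_l|^2\le1$. This gives the
second part of \eqref{eq:approximation}. Also
$\E|x-\bar x_L|^2\le\Ent(x)/Q\le\delta^2$.

We have $|\Delta_0|\le1$, and for $l\ge1$ the vector $\Delta_l$ is
$2^{-l/2}$-subgaussian by conditional Jensen. Thus
$\Sigma_l=2^l\E\Delta_l\Delta_l^T\preceq\Id$. To bound the sum of these
matrices, we damp the increments by the deterministic contractions
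\[
 \Lambda_l=\Big(\Id+\delta^2\sum_{k\le l}\Sigma_k\Big)^{-1},\qquad\Lambda_{-1}=\Id .
\]
The resolvent identity gives
\[
 \Lambda_{l-1}-\Lambda_l
 =\delta^2\Lambda_l\Sigma_l\Lambda_l
  +\delta^4\Lambda_l\Sigma_l\Lambda_{l-1}\Sigma_l\Lambda_l ,
\]
so $\sum_l\Lambda_l\Sigma_l\Lambda_l\preceq\delta^{-2}\Id$. The discarded
part $e_l=\sum_{k\le l}(\Id-\Lambda_k)\Delta_k$ is a martingale, and
\[
 \E|e_L|^2\le\sum_l2^{-l}\tr(\Id-\Lambda_l)
 \le\delta^2\sum_l2^{-l}\sum_{k\le l}\tr\Sigma_k\le2\delta^2 .
\]
Define $\xi_l=\Lambda_l\Delta_l\one_{\{\max_{k\le l}|e_k|\le1\}}$ and
$y_l=\sum_{k\le l}\xi_k$. Then \eqref{eq:increments} holds, because
$|\ip v{\xi_l}|\le|\ip{\Lambda_lv}{\Delta_l}|$. Each $y_l$ is zero or equals
$\bar x_k-e_k$ for some $k$ with $|e_k|\le1$, so $|y_l|\le2$. By Doob's
inequality, $y_L=\bar x_L-e_L$ outside an event of probability at most
$2\delta^2$. Hence $\E|x-y_L|\le C\delta$.
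\end{proof}

\section{The minoration at one scale}
\label{sec:experiment}

\begin{proposition}\label{prop:one-scale}
Let $T$ consist of $m\ge2$ tensors whose mutual distances lie in $[1/32,1]$.
If $A$ is uniform on $T$ and $p=\log m$, then
\begin{equation}\label{eq:one-scale}
 \sqrt p\le C\,V(A)+Cp^{-1/4}S(T).
\end{equation}
\end{proposition}

For bounded $p$ this follows from $S(T)\ge c\diam T$. We therefore assume
that $p$ is large, and we write $V=V(A)$.

\subsection{The experiment}

There are $Q^2$ rounds. Let $\cF_t$ be generated by the messages of the first
$t$ rounds. Let $\nu_t$ be the law of $A$ given $\cF_{t-1}$, let $M_t$ be its
mean, and put $D_t=A-M_t$. In round $t$ the following objects are constructed
for the law $\nu_t$.
\begin{enumerate}
\item Take a list $\cX$ attaining at least $F(\nu_t)/2$, and let
$x=x(A)\in\cX$ maximize $D_t$. Apply Lemma~\ref{lem:multiscale} to each
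$x_j$, obtaining $Z_{j,l}$, $y_{j,l}$ and $\xi_{j,l}$. Draw an independent
level $\ell\in\{0,\ldots,L\}$ with $\Prob(\ell\ge l)=2^{-l}$. Disclose $\ell$
and all $Z_{j,l}$ with $l\le\ell$.
\item Draw and disclose an independent $\chi_t\in\{0,1\}$ with
$\Prob(\chi_t=1)=1/Q$. If $\chi_t=1$, also disclose a cheap $Z$ attaining at
least $U(\nu_t)/2$ and, for each $i\ne j$, a cheap pair $(u,Y)$ attaining at
least $G_{ij}(\nu_t)/2$.
\end{enumerate}
The $d$ sequences $(Z_{j,l})_l$, the variable $Z$ and the pairs $(u,Y)$ are
generated independently given $A$ and $\cF_{t-1}$. Resampling $Y$ inside its
cell of a fine finite partition preserves the law of $(u,Y)$, does not
increase information, and changes the expectation in $G_{ij}$ arbitrarily
little. We may thus assume that each $\nu_t$ takes finitely many values, so
the choices raise no question of measurability.

By \eqref{eq:approximation}, the first message carries information at most
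$d$ about $A$. The second carries at most $Cq/Q\le C$. The total is at most
$C_1Q^2$, where $C_1$ depends only on $d$. We take $Q$ to be the largest power
of two with $C_1Q^2\le p/4$. Since $\norm{D_t}<1/64$ forces $A$ to be the
point of $T$ nearest to $M_t$, Fano's inequality gives
$\Prob(\norm{D_t}\ge1/64)\ge1/2$. Hence
\begin{equation}\label{eq:fano}
 \E\norm{D_t}\ge1/128\qquad(1\le t\le Q^2).
\end{equation}
We now bound the time averages of the terms in \eqref{eq:reduction}. Write
$\overline F=Q^{-2}\sum_t\E F(\nu_t)$, and define $\overline G_{ij}$ and
$\overline U$ in the same way. From now on $g$ is independent of $A$ and of
the whole experiment.

\subsection{The rare messages}

\begin{lemma}\label{lem:rare}
We have $\overline U\le CV/\sqrt Q$ and
$\overline G_{ij}\le CV/\sqrt Q+C\lambda$.
\end{lemma}
\begin{proof}
Condition on the schedule $\chi=(\chi_t)$. This changes neither the law of $A$
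nor the posteriors $\nu_t$. Let $R=\sum_t\chi_t$, and let all sums below run
over the rounds with $\chi_t=1$. It suffices to show that, under this
conditioning,
\begin{equation}\label{eq:rare}
 \sum_t\E U(\nu_t)\le C\sqrt R\,V,\qquad
 \sum_t\E G_{ij}(\nu_t)\le C\sqrt R\,V+CR\lambda .
\end{equation}
Indeed, $\chi_t$ is independent of $\nu_t$ and $\E R=Q$, so averaging
\eqref{eq:rare} over $\chi$ gives the lemma.

Let $B_t=\E[D_t\mid\cF_{t-1},Z]$, where $Z$ is the variable disclosed in round
$t$. Put $\zeta_t=\nabla B_t(g)/|\nabla B_t(g)|$, with $0/0=0$. By
\eqref{eq:gradient},
\[
 \E\ip{\nabla D_t(g)}{\zeta_t}=\E|\nabla B_t(g)|\ge c\,\E U(\nu_t).
\]
Hoeffding's lemma shows that $\sum_t\zeta_t^\circ$ is $C\sqrt R$-subgaussian
given $g$. The first bound in \eqref{eq:rare} follows from
\eqref{eq:centering}.

For the second, take $(i,j)=(1,2)$ and let $(u_t,Y_t)$ be the disclosed pair.
Put
\[
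 w_t=(D_t)_{u_t}g_2,\qquad
 \epsilon_t=\one_{\{\norm{(D_t)_{u_t}}_{\HS}\le\lambda\}}\sgn\ip{w_t}{Y_t}.
\]
Integration in $g_2$ gives
\begin{equation}\label{eq:signs}
 \E\,\epsilon_t\ip{w_t}{Y_t}\ge c\,\E G_{12}(\nu_t),\qquad
 \E|\epsilon_tw_t|^2\le\lambda^2 .
\end{equation}
The signs are not adapted, so we enlarge the filtration by the whole sequence
$\epsilon=(\epsilon_t)$. Let $\cG_t$ be generated by $\epsilon$, $g_2$,
$\cF_{t-1}$ and $u_t$. Given $(g_2,\cF_{t-1},u_t)$, the vector $Y_t$ is
standard Gaussian. By the chain rule,
\[
 \sum_t\E\,\KL\big(\operatorname{law}(Y_t\mid\cG_t)\Vert\gamma\big)
 =\sum_t\MI(\epsilon;Y_t\mid g_2,\cF_{t-1},u_t)\le R\log3 .
\]
The transportation inequality supplies $Y_t'$, measurable with respect to
$\cG_t$ and $Y_t$ and standard Gaussian given $\cG_t$, such that
$\sum_t\E|Y_t-Y_t'|^2\le2R\log3$. By \eqref{eq:signs} and Cauchy--Schwarz,
\[
 \sum_t\E\,\epsilon_t\ip{w_t}{Y_t-Y_t'}\le2R\lambda .
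\]
The vector $\epsilon_t(M_t)_{u_t}g_2$ is $\cG_t$-measurable, so its inner
product with $Y_t'$ has mean zero. The blocks $g_3,\ldots,g_d$ have not been
used so far. Hence \eqref{eq:sign} gives
\[
 \sum_t\E\,\epsilon_t\ip{w_t}{Y_t'}=\E\ip{\nabla A(g)}h,\qquad
 h=\Big(\sum_t\epsilon_t\sigma_{u_t}(g)Y_t',0,\ldots,0\Big).
\]
Each $Y_t'$ is measurable with respect to the later fields $\cG_{t'}$, and its
coefficient is bounded and measurable with respect to $\cG_t$ and $g$. So $h$
is $C\sqrt R$-subgaussian given $g$, and the last expectation is at most
$C\sqrt R\,V$. This proves \eqref{eq:rare}.
\end{proof}

\subsection{The multiscale messages}

Here we use the randomized multilevel estimator of Rhee and Glynn \cite{RG}.

\begin{lemma}\label{lem:frequent}
We have $\overline F\le C\delta+K(V/Q+S/Q^{3/2})$.
\end{lemma}
\begin{proof}
Fix a round $t$ and condition on $\cF_{t-1}$. Let $u_{j,l}$ be the tuple with
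entry $y_{i,l}$ in the slots $i<j$ and entry $y_{i,l-1}$ in the slots $i>j$.
Define $\zeta_t\in\HH$ by its blocks
\[
 (\zeta_t)_j=\sum_{l\le\ell}2^l\sigma_{u_{j,l}}(g)\,\xi_{j,l}.
\]
This vector is determined by $g$ and the messages. Averaging over $\ell$
removes the factors $2^l$, and averaging over $g$ inserts $u_{j,l}$ by
\eqref{eq:sign}. The resulting sum over $(l,j)$ telescopes, so
\begin{equation}\label{eq:unbiased}
 \E\ip{\nabla D_t(g)}{\zeta_t}=\E D_t(y_{1,L},\ldots,y_{d,L})
 \ge F(\nu_t)/2-C\delta .
\end{equation}
The inequality uses \eqref{eq:approximation} and $\norm{D_t}\le1$.

Next condition on $g$ as well. For $v\in\HH$ put
$a_l=\sum_j|\ip{v_j}{\xi_{j,l}}|$. Then
$|\ip v{\zeta_t}|\le C\sum_{l\le\ell}2^la_l$, and the $a_l$ are independent of
$\ell$. Use Cauchy--Schwarz, the bound
$\E2^{\ell/2}\one_{\{\ell\ge l\}}\le C2^{-l/2}$, and \eqref{eq:increments}
to get
\begin{equation}\label{eq:variance}
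 \E\ip v{\zeta_t}^2\le C\,\E\,2^{\ell/2}\sum_{l\le\ell}2^{3l/2}a_l^2
 \le C\sum_l2^l\,\E a_l^2\le K|v|^2 .
\end{equation}
For $k\ge3$, conditioning on $\ell$ and using \eqref{eq:increments} gives
\[
 \E|\ip v{\zeta_t}|^k\le\sum_{l\le L}2^{-l}\big(C\sqrt k\,2^{l/2}|v|\big)^k
 \le\big(C\sqrt k\,|v|\big)^kQ^{k/2-1}.
\]
Expanding the exponential, we obtain
\begin{equation}\label{eq:mgf}
 \E e^{\ip v{\zeta_t^\circ}}\le e^{K|v|^2}\qquad(|v|^2\le1/Q).
\end{equation}
Since $|\zeta_t|\le C2^\ell$, we also have
\begin{equation}\label{eq:norm-moments}
 \E|\zeta_t^\circ|^2\le C_2Q,\qquad\E|\zeta_t^\circ|^4\le CQ^3,
\end{equation}
for some $C_2\ge1$ depending only on $d$.

Put $h=Q^{-1}\sum_t\zeta_t^\circ$, the sum running over all $Q^2$ rounds. For
the rest of this paragraph we condition on $g$ only. Iterating \eqref{eq:mgf}
gives $\E e^{\ip vh}\le e^{K|v|^2}$ for $|v|^2\le Q$. Thus, for unit $v$,
\begin{equation}\label{eq:tail}
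 \Prob(|\ip vh|\ge s)\le2e^{-s^2/(4K)}\qquad(0\le s\le2K\sqrt Q).
\end{equation}
To remove the restriction on $s$ we truncate $h$. Write
\[
 |h|^2=Q^{-2}\sum_t|\zeta_t^\circ|^2
   +2Q^{-2}\sum_t\Big\langle\sum_{t'<t}\zeta_{t'}^\circ,\zeta_t^\circ\Big\rangle .
\]
By \eqref{eq:norm-moments}, the first term is at most $C_2Q$ plus a martingale
sum with second moment at most $CQ$. The second term is a martingale sum. By
\eqref{eq:variance} and \eqref{eq:norm-moments}, its second moment is at most
$4Q^{-4}\cdot Q^2\cdot K\cdot C_2Q^3$. So $|h|^2\le C_2Q+\eta$ with
$\E\eta^2\le KQ$. Let $\widehat h$ be the radial projection of $h$ onto the
ball of radius $\varrho=\sqrt{2C_2Q}$. Then
\[
 \E|h-\widehat h|\le\frac{\E(\eta-C_2Q)_+}\varrho
 \le\frac{\E\eta^2}{C_2Q\varrho}\le\frac K{\sqrt Q}.
\]
We may take $K$ in \eqref{eq:tail} so large that $\varrho<2K\sqrt Q$. Since
$|\ip v{\widehat h}|\le\min(|\ip vh|,\varrho)$, the tail bound
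\eqref{eq:tail} holds for $\widehat h$ and all $s\ge0$. Consequently
$\widehat h-\E[\widehat h\mid g]$ is $K$-subgaussian given $g$.

Both $h$ and $\nabla D_1(g)$ have mean zero given $g$, where $D_1=A-\E A$.
Using \eqref{eq:gradient}, we get
\begin{align*}
 \E\ip{\nabla A(g)}h
 &=\E\big\langle\nabla D_1(g),\widehat h-\E[\widehat h\mid g]\big\rangle
   +\E\ip{\nabla D_1(g)}{h-\widehat h}\\
 &\le KV+KS/\sqrt Q .
\end{align*}
By \eqref{eq:centering} and \eqref{eq:unbiased}, the left side is at least
$Q(\overline F/2-C\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one-scale}]
Apply Proposition~\ref{prop:reduction} to $\nu_t$, take expectations, and
average over $t$. By \eqref{eq:superadditive}, $\E V(\nu_t)\le V$. Combining
\eqref{eq:fano} with Lemmas~\ref{lem:rare} and~\ref{lem:frequent}, and
recalling that $\lambda/\sqrt q=\delta$, we obtain
\[
 \frac1{128}\le C\delta+K\Big(\frac VQ+\frac S{Q^{3/2}}\Big).
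\]
Fix $\delta=\delta(d)$ so that $C\delta\le1/256$. Then $K$ depends only on
$d$, and $Q$ is as large as required once $p\ge p_0(d)$. Since $Q$ is
comparable to $\sqrt p$, this proves \eqref{eq:one-scale}.
\end{proof}

\section{Summation over scales and optimality}
\label{sec:partition}

Let $T$ again be an arbitrary finite set and put $S=S(T)$. For nonempty
$E\subset T$, let $\Phi(E)$ be the supremum of $V(\nu)^2$ over the laws $\nu$
on $E$. This functional is monotone, and $0\le\Phi\le CS^2$ by
Lemma~\ref{lem:width}. Let $B(t,s)$ denote the closed ball with centre $t$ and
radius $s$.

\begin{lemma}[Growth]\label{lem:growth}
Let $E\subset T$ have diameter at most $\rho>0$ and let $m=2^{2^n}$. Suppose
that $t_1,\ldots,t_m\in E$ are at mutual distances at least $\rho/16$ and
that $\emptyset\ne H_k\subset E\cap B(t_k,\rho/64)$. Then
\[
 \Phi(E)\ge\min_k\Phi(H_k)+c2^n\rho^2-C2^{-n/2}S^2 .
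\]
\end{lemma}
\begin{proof}
Take $Z$ uniform on $\{1,\ldots,m\}$. Given $Z=k$, draw $A$ from a nearly
optimal law on $H_k$. The $m$ values of $M=\E[A\mid Z]$ lie in $\conv E$, and
their mutual distances lie in $[\rho/32,\rho]$. The set of these values has
expected supremum at most $S$. Proposition~\ref{prop:one-scale}, applied to
$M/\rho$, gives $V(M)^2\ge c2^n\rho^2-C2^{-n/2}S^2$. Now use
\eqref{eq:superadditive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We follow Talagrand's greedy partitioning scheme \cite{TalagrandBook}, and may
assume $\#T\ge2$. Each cell carries a label that bounds its diameter. The
label of $T$ is $\diam T$.

To split a cell $E\in\cA_n$ with label $\rho$, put $m=2^{2^n}$ and $E_1=E$. As
long as $k\le m$ and $E_k\ne\emptyset$, choose $t_k\in E_k$ to maximize
$\Phi(H_k)$, where $H_k=E_k\cap B(t_k,\rho/64)$. If $k<m$, make
$E_k\cap B(t_k,\rho/16)$ a cell of $\cA_{n+1}$ with label $\rho/8$, and remove
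it from $E_k$ to form $E_{k+1}$. If $E_m$ is reached and is nonempty, make it a
cell with label $\rho$. The resulting sequence is admissible. The numbers
$\Phi(H_k)$ are nonincreasing, so Lemma~\ref{lem:growth} shows that every
nonempty $H\subset E_m$ with $\diam H\le\rho/64$ satisfies
\begin{equation}\label{eq:drop}
 \Phi(H)\le\Phi(H_m)\le\Phi(E)-c2^n\rho^2+C2^{-n/2}S^2 .
\end{equation}

Fix $A\in T$. Let $\rho_n$ be the label of $\cA_n(A)$ and put
$a_n=2^n\rho_n^2$. The set $J=\{n:\rho_{n+1}=\rho_n\}$ is finite because $T$
is finite. Let $n_1<\cdots<n_s$ be the elements $n\in J$ with $n+1\notin J$.
Put $\Phi_i=\Phi(\cA_{n_i}(A))$ for $i\le s$ and $\Phi_i=0$ for $i>s$. If
$i+2\le s$, then $\cA_{n_{i+2}}(A)$ is a subset of $\cA_{n_i+1}(A)$ with
diameter at most $\rho_{n_i}/64$. Apply \eqref{eq:drop} to this set, or to
$\{A\}$ if $i+2>s$. This gives
\[
 ca_{n_i}\le\Phi_i-\Phi_{i+2}+C2^{-n_i/2}S^2 ,
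\]
and hence $\sum_ia_{n_i}\le CS^2$. We have $a_{n+1}=2a_n$ for $n\in J$ and
$a_{n+1}=a_n/32$ otherwise. Therefore
$\sum_{n\in J}a_n\le2\sum_ia_{n_i}$, the series $\sum_na_n$ converges, and
\[
 \sum_na_n\le a_0+2\sum_{n\in J}a_n+\frac1{32}\sum_na_n .
\]
Since $a_0\le CS^2$ by \eqref{eq:gradient}, we get $\sum_na_n\le CS^2$. This
proves \eqref{eq:main}.

Suppose $N(T,\varepsilon)\ge2$, and let $n$ be the largest index with
$\#\cA_n<N(T,\varepsilon)$. Some cell of $\cA_n$ has diameter greater than
$\varepsilon$, so $2^n\varepsilon^2\le CS^2$. As
$N(T,\varepsilon)\le2^{2^{n+1}}$, we obtain \eqref{eq:sudakov}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Taking $n_3=\cdots=n_d=1$ reduces the claim to $d=2$. Choose a numerical $C_0$
such that at least half of the $n\times n$ sign matrices $W$ satisfy
$\norm W\le C_0\sqrt n$. With
$\Lambda=\operatorname{diag}(i^{-1/2})_{i\le n}$, put
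\[
 T_n=\big\{n^{-1/2}\Lambda W:\ W\in\{-1,1\}^{n\times n},\ \norm W\le C_0\sqrt n\big\}.
\]
Then $S(T_n)\le C_0\,\E|\Lambda g_1|\,\E|g_2|\le C\sqrt{n\log n}$. Two elements
with the same first $k$ rows are at distance at most $2C_0(k+1)^{-1/2}$. There
are at most $2^{kn}$ choices of these rows, which gives
$\varepsilon^2\log N(T_n,\varepsilon)\le Cn$.

Let $\mu$ be uniform on $T_n$ and let $k\le n$. If two elements are at
distance at most $k^{-1/2}$, then each of their first $k$ rows differs in at
most $n/4$ signs. By Hoeffding's inequality, a set of diameter at most
$k^{-1/2}$ has measure at most $2e^{-kn/8}$.

Fix an admissible sequence and an index $j$ with $n\le2^j\le n^2/64$. Take
$k=\lceil32\cdot2^j/n\rceil\le n$. The cells of $\cA_j$ with diameter at most
$k^{-1/2}$ have total measure at most $2\cdot2^{2^j}e^{-4\cdot2^j}\le1/2$.
Thus $2^{j/2}\diam\cA_j(A)\ge\sqrt{n/33}$ on a set of measure at least $1/2$.
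There are at least $c\log n$ such indices $j$. Summing the $\beta$th powers
and integrating with respect to $\mu$ gives
$\gamma_{2,\beta}(T_n)\ge c\sqrt n(\log n)^{1/\beta}$.
\end{proof}

\begin{corollary}[Polynomials in one Gaussian vector]\label{cor:polynomials}
Let $\mathcal P$ be a finite family of real polynomials of degree at most $d$
on $\R^n$. Let $\mathcal P_d$ be the set of their homogeneous parts of degree
$d$, with the uniform norm on the Euclidean unit ball. If $z$ is standard
Gaussian in $\R^n$, then
\[
 \gamma_{2,2}(\mathcal P_d)\le C\,\E\max_{P\in\mathcal P}|P(z)|.
\]
\end{corollary}
\begin{proof}
Let $A_P$ be the symmetric tensor for which $A_P(x,\ldots,x)$ is the part of
$P$ of degree $d$. With independent random signs $\epsilon_j$, polarization
gives
\[
 d!\,d^{-d/2}A_P(g)=\E_\epsilon\Big[\epsilon_1\cdots\epsilon_d\,
 P\Big(d^{-1/2}\sum_j\epsilon_jg_j\Big)\Big].
\]
For fixed signs the argument of $P$ is standard Gaussian, so
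$S(\{A_P\})\le C\,\E\max_P|P(z)|$. The injective norm dominates the uniform
norm on the unit ball, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} is optimal among the functionals $\gamma_{2,\beta}$,
but it is a lower bound only and does not characterize $S(T)$. We have not
tried to optimize the dependence of the constant on $d$.
\end{remark}

\end{document}
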